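\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\title[Scaling at gelation with diffusion]{The scaling hypothesis at gelation
for Smoluchowski's coagulation equation with diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that solutions of the discrete coagulation--diffusion equation become
self-similar at every gel point. This holds in space dimension at most five,
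for all bounded initial data decaying rapidly in the size variable, all kernels
asymptotic to $ij$, and all diffusion rates with a positive limit. The profile
and the exponents are those of the Flory--Stockmayer theory. In dimensions $7$
to $15$ we exhibit a solution with a different exponent.
\end{abstract}

\maketitle

\section{Introduction}

Clusters which diffuse in space and merge in pairs are modelled by the system
\begin{equation}\label{eq:CD}
\partial_tc_k=d_k\Delta c_k+\frac12\sum_{i+j=k}K(i,j)c_ic_j
-c_k\sum_{j\geq1}K(k,j)c_j,\qquad k\geq1 ,
\end{equation}
where $c_k(t,x)\geq0$ is the concentration of clusters of size $k$ at time $t$
and position $x\in\R^n$ (see \cite{BLL} for background). We assume throughout
that
\begin{align}
&d_k>0,\qquad \lim_{k\to\infty}d_k=1,\tag{H1}\\
&K(i,j)=\kappa_{ij}\,ij,\qquad 0\leq\kappa_{ij}=\kappa_{ji}\leq\kappa^*,\qquad
\lim_{\min(i,j)\to\infty}\kappa_{ij}=1 .\tag{H2}
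\end{align}
Other positive limits reduce to these by a change of units. No rate of
convergence and no smallness is assumed. The class contains the multiplicative
kernel, the polymerisation kernels $(i+A)(j+A)$ with $A>-1$, and non-solvable
kernels such as $ij+(ij)^{2/3}$.

In this paper we determine how gelation sets in for \eqref{eq:CD}. We show that
for $n\leq5$, near any point where a gel first forms, the distribution of large
clusters approaches
\begin{equation}\label{eq:G}
G(t,\xi)=\frac1{\sqrt{2\pi}}\,\xi^{-5/2}e^{-t^2\xi/2},\qquad t<0,\quad\xi>0,
\end{equation}
the self-similar solution of the spatially homogeneous equation with
multiplicative kernel. Here $\xi$ is a rescaled size and $-t$ is the rescaled
time left until gelation.

Let us recall what is known. Write $M_m=\sum_kk^mc_k$. As long as enough moments
are finite, the mass satisfies the conservation law
\begin{equation}\label{eq:mass}
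\partial_tM_1=\Delta\sum_kd_kkc_k ,
\end{equation}
and \emph{gelation} is the failure of this identity. The \emph{scaling
hypothesis} asserts that the size distribution becomes self-similar as the
gelation time is approached. Without space dependence and for the multiplicative
kernel it was proved by Menon and Pego \cite{MP}, and Ca\~nizo, Lods and Throm
\cite{CLT} obtained a rate from a contraction estimate for the Laplace
transform. For the related bounded-size random graph processes, which also have
no spatial variable, the classical critical behaviour was established by Riordan
and Warnke \cite{RW}.

With diffusion, most of the literature gives conditions which exclude gelation;
see \cite{CDF,BDF} and the recent work \cite{Bo}. Gelation times for a different
spatial model are studied in \cite{KM}. The question of how the transition
occurs in \eqref{eq:CD} was raised by Herrero, Vel\'azquez and Wrzosek
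\cite{HVW}, who showed that some solutions gel in finite time, related this to
blow-up in a semilinear heat equation, and derived a gelation profile. If
$d_k\equiv1$ and $K(i,j)=ij$, the Laplace transform of \eqref{eq:CD} is the
Burgers equation with transverse viscosity. For that equation with $n=1$, Collot,
Ghoul and Masmoudi \cite{CGM} constructed self-similar singularities, including
a stable one, from data close to a concentrated profile. To our knowledge the
scaling hypothesis for general data was open even in this special case. When
$d_k$ or $\kappa_{ij}$ is not constant, there is in general no closed equation
for the Laplace transform or for any moment.

We consider nonnegative initial data such that
\begin{equation}\tag{H3}
\sup_kk^m\|c_k(0)\|_{L^\infty(\R^n)}<\infty\qquad\text{for every }m .
\end{equation}
This includes periodic data and hence, by reflection, the no-flux problem in a
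box. A \emph{regular solution} on $[0,T)$ is a nonnegative mild solution for
which the bounds (H3) hold uniformly on $[0,T']$ for each $T'<T$.

\begin{prop}\label{prop:wp}
Under \textup{(H1)--(H3)} there is a unique regular solution, defined on a
maximal interval $[0,T)$ with $0<T\leq\infty$.
\end{prop}

From now on $c$ is this solution. If $T<\infty$, $a\in\R^n$ and $\lambda>0$, we
write
\[
f^\lambda(t,x)=f(T+\lambda^2t,\,a+\lambda x),\qquad -T/\lambda^2\leq t<0 .
\]
Let $\chi$ be the multiple of $(1-|x|^2)_+^4$ with integral one, and set
\begin{equation}\label{eq:ws}
w(a,\lambda)=\lambda^2\int M_2^\lambda(-1,x)\chi(x)\dd x,\qquad
s(\lambda)=\lambda^2\int M_3^\lambda(-1,x)\chi(x)\dd x .
\end{equation}
Thus $s/w$ is the typical cluster size $M_3/M_2$ near $a$ at time $T-\lambda^2$.
We call $a$ a \emph{gel point} if $\limsup_{\lambda\to0}w(a,\lambda)>0$; the
name is justified by Theorem~\ref{th:gel}. Convergence against test functions in
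$C_c(\R^n)$ is called \emph{vague}.

\begin{theo}[\textbf{\textit{scaling at a gel point}}]\label{th:main}
Assume \textup{(H1)--(H3)}, $n\leq5$ and $T<\infty$. Let $a$ be a gel point and
$s=s(\lambda)$. Then the following hold as $\lambda\to0$.
\begin{enumerate}
\item[(i)] $w(a,\lambda)\to1$, and $s(\theta\lambda)/s(\lambda)\to\theta^{-4}$
for every $\theta>0$. In particular the typical size at time $t$ is
$(T-t)^{-2+o(1)}$.
\item[(ii)] For every continuous $f$ on $[0,\infty)$ with
$|f(\xi)|\leq C(1+\xi)$,
\begin{equation}\label{eq:conv}
\lambda^2\sum_kk^2f(k/s)\,c_k^\lambda(t,x)\longrightarrow
\int_0^\infty\xi^2f(\xi)G(t,\xi)\dd\xi
\end{equation}
strongly in $L^q_\loc((-\infty,0)\times\R^n)$ for every $q<\infty$, and vaguely
in $x$ for each fixed $t<0$.
\item[(iii)] For every $\xi_0>0$,
\[
\lambda^2s\sum_{k>\xi_0s}k\,c_k^\lambda(t,x)\longrightarrow
\int_{\xi_0}^\infty\xi\,G(t,\xi)\dd\xi
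\]
vaguely in $x$, uniformly for $t\in[-1,0)$.
\end{enumerate}
\end{theo}

At $t=0$ the limit in (iii) equals $\sqrt{2/(\pi\xi_0)}$. This is the integrated
form of the Flory--Stockmayer law $c_k\propto k^{-5/2}$ at the gelation time.

\begin{theo}[\textbf{\textit{existence of gel points}}]\label{th:gel}
Assume \textup{(H1)--(H3)}.
\begin{enumerate}
\item[(i)] If all $\kappa_{ij}$ are positive and the data are periodic and
nonzero, then $T<\infty$.
\item[(ii)] If $n\leq5$, $T<\infty$, and the data are periodic or have
$M_1(0)\in L^1(\R^n)$, then there is a gel point.
\item[(iii)] Let $n\leq5$, let $a$ be a gel point and let $U$ be an open
neighbourhood of $(T,a)$. Then $c$ has no nonnegative extension to $U$ with
$M_1\in L^2(U)$ which satisfies both \eqref{eq:CD} and \eqref{eq:mass} in
$\mathcal D'(U)$.
\end{enumerate}
\end{theo}

For data independent of $x$, these two theorems prove the scaling hypothesis for
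the homogeneous Smoluchowski equation with any positive kernel satisfying (H2).
In the special case mentioned above we obtain more.

\begin{theo}[\textbf{\textit{equal diffusion rates}}]\label{th:equal}
In Theorem~\ref{th:main}, let $d_k\equiv1$ and $K(i,j)=ij$. Then the convergence
\eqref{eq:conv} is locally uniform in $(t,x)$, and $\lambda^4s(\lambda)$ tends
to a limit in $(0,\infty)$.
\end{theo}

\begin{theo}[\textbf{\textit{high dimensions}}]\label{th:high}
Let $7\leq n\leq15$, $d_k\equiv1$ and $K(i,j)=ij$. There are bounded initial
data consisting of monomers for which $T=1$, the origin is a gel point,
$w(0,\lambda)$ is constant, and $\lambda^{4+2\gamma}s(\lambda)$ tends to a limit
in $(0,\infty)$ for some $\gamma>0$.
\end{theo}

The restriction on the dimension is therefore not an artefact of the proof. It
comes from the equation $v_t=\Delta v+v^2$, which is Sobolev subcritical exactly
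for $n\leq5$. We do not treat $n=6$ or $n\geq16$, diffusion rates tending to
zero, or the evolution after time $T$.

The proof has three steps. First, blow-up limits of $M_2$ solve
$v_t=\Delta v+v^2$, so the Liouville theorems of \cite{MZ,Q} apply. We control
the varying diffusion rates by separating finitely many sizes from the rest, as
in \cite{BDF}, and we use a doubling argument of the type introduced in
\cite{PQS}. Second, we show that $M_3$ becomes flat on the parabolic scale,
although its magnitude is not known in advance, and we bound $M_4$ in terms of
it. Third, we identify the limit by the technique of \cite{CLT}: two Laplace
transforms with the same low moments differ by a high power of the Laplace
variable, and this difference contracts along characteristics. Here the moments
agree only in the blow-up limit, so we run the estimate from time $-\infty$.

\subsection{Organization of the paper}
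Section~\ref{sec:lin} contains the linear estimates and the proof of
Proposition~\ref{prop:wp}. In Section~\ref{sec:M2} we study the second moment
and prove Theorem~\ref{th:gel}. Theorem~\ref{th:main} is proved in
Section~\ref{sec:size}, and Theorems~\ref{th:equal} and~\ref{th:high} in
Section~\ref{sec:equal}.

\section{Moment equations and linear estimates}\label{sec:lin}

For a weight $g$ of polynomial growth, a regular solution satisfies
\begin{equation}\label{eq:weak}
\partial_t\sum_kg(k)c_k=\Delta\sum_kd_kg(k)c_k
+\frac12\sum_{i,j}K(i,j)\bigl(g(i+j)-g(i)-g(j)\bigr)c_ic_j
\end{equation}
in distributions. With $z=\sum g(k)c_k$ and $r=\sum(d_k-1)g(k)c_k$, we write
this as
\begin{equation}\label{eq:lin}
\partial_tz=\Delta(z+r)+Vz+S ,
\end{equation}
taking $V=0$ where $z=0$. We need two families of weights. For $z=M_m$ with
$m\geq3$,
\begin{equation}\label{eq:Mm}
VM_m=m\sum_{i,j}\kappa_{ij}i^mj^2c_ic_j,\qquad
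0\leq S\leq C_m\sum_{l=3}^{m-1}M_lM_{m+2-l},
\end{equation}
so that $S=0$ for $m=3$. Next let $g_\eta(k)=k(1-e^{-\eta k})/\eta$ for
$\eta>0$, let $g_0(k)=k^2$, and put $Y_\eta=\sum g_\eta(k)c_k$. In particular
$Y_0=M_2$. For $z=Y_\eta$ we have $S=0$ and
\begin{equation}\label{eq:Y}
VY_\eta=\sum_{i,j}\kappa_{ij}\,i^2e^{-\eta i}g_\eta(j)c_ic_j,\qquad
0\leq V\leq\kappa^*Y_\eta\leq\kappa^*M_2 ,
\end{equation}
because $k^2e^{-\eta k}\leq g_\eta(k)\leq k^2$.

The gain term for $c_k$ involves only smaller sizes. By the maximum principle
and induction, each $c_k$ is therefore bounded on bounded time intervals, in
terms of the data. Splitting off finitely many sizes, (H1) gives
\begin{equation}\label{eq:r0}
|r|\leq\eps z+C_\eps\qquad\text{for every }\eps>0
\end{equation}
for each of these weights, with $C_\eps$ independent of $\eta$. The same
splitting applies to (H2). Thus, if $T<\infty$, there is a function
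$\omega(A)\to0$ as $A\to\infty$ such that for all $A\geq1$, on
$[0,T)\times\R^n$,
\begin{equation}\label{eq:err}
\begin{aligned}
|r|&\leq\omega(A)(z+A)&&\text{for }z=Y_\eta,\ M_3,\ M_4,\\
\sum_{i,j}|\kappa_{ij}-1|\,i^mj^2c_ic_j&\leq\omega(A)(M_2+A)M_m
&&\text{for }m=2,3,4 .
\end{aligned}
\end{equation}

We fix $p=n+2$ and $q_0=(n+1)/n$, and note that $p'<q_0<(n+2)/n$. Given a
bounded interval $I=(t_0,t_1)$ and $b\in[0,2]$, define
\[
\|f\|_{q,b}=\sup_{x\in\R^n}e^{-b|x|}\|f\|_{L^q(I\times B_1(x))},\qquad
[\mu]_b=\sup_{x\in\R^n}e^{-b|x|}\,|\mu|(B_1(x)),
\]
where $\mu$ is a function or a measure on $\R^n$. Let $P_t=e^{t\Delta}$, and for
$\beta\geq0$ let
$\G_\beta f(t)=\int_{t_0}^te^{-\beta(t-t')}P_{t-t'}f(t')\dd t'$ and $\G=\G_0$.
With constants depending only on $n$, the exponents and an upper bound for
$|I|$,
\begin{equation}\label{eq:heat}
\begin{aligned}
\|\Delta\G_\beta f\|_{q,b}&\leq C\|f\|_{q,b}&&(1<q<\infty),\\
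\|\G_\beta f\|_{q,b}&\leq C(1+\beta)^{-1/2}\|f\|_{\tilde q,b}
&&(0\leq1/\tilde q-1/q\leq1/p),\\
\|P_{t-t_0}\mu\|_{q_0,b}&\leq C[\mu]_b .
\end{aligned}
\end{equation}
To see this, decompose $\R^n$ into unit cubes. Distant cubes contribute a
Gaussian series. For neighbouring cubes use Young's inequality and the parabolic
Calder\'on--Zygmund estimate \cite[Ch.~IV]{LSU}. The first bound is uniform in
$\beta$ because $\G_\beta=\G(1-\beta\G_\beta)$ and the operators
$\beta\G_\beta$ are uniformly bounded. We also use the elementary bound
\begin{equation}\label{eq:ptw}
|P_t\mu(x)|+|\nabla P_t\mu(x)|\leq Ce^{b|x|}[\mu]_b,\qquad \tfrac12\leq t\leq1 .
\end{equation}

\begin{lem}\label{lem:apriori}
Let $q_0\leq q<\infty$. Let $z\geq0$, $r$, $V$, $S$ be bounded and satisfy
\eqref{eq:lin} on $I\times\R^n$, with $z$ vaguely continuous in $t\in\bar I$ and
\[
|r|\leq\eps z+L,\qquad\|V\|_{p,0}+\|S\|_{q,b}+[z(t_0)]_b\leq L .
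\]
If $\eps\leq\eps_0(n,q,|I|)$, then $\sup_t[z(t)]_b$ and $\|z\|_{q_0,b}$ are
bounded in terms of $n,q,|I|,L$. So is the norm $\|z\|_{q,b}$ on
$(t_0+\delta,t_1)$, with a bound depending also on $\delta>0$. If $z(t_0)\leq L$
pointwise, one may take $\delta=0$.
\end{lem}

\begin{proof}
Let a tilde denote multiplication by $e^{-\beta(t-t_0)}$. Then
\begin{equation}\label{eq:duh}
\tilde z=e^{-\beta(t-t_0)}P_{t-t_0}z(t_0)+\Delta\G_\beta\tilde r
+\G_\beta(V\tilde z+\tilde S).
\end{equation}
For $q_0\leq\bar q\leq q$, H\"older's inequality and \eqref{eq:heat} give
\[
\|\Delta\G_\beta\tilde r+\G_\beta(V\tilde z+\tilde S)\|_{\bar q,b}
\leq C\bigl(\eps+L(1+\beta)^{-1/2}\bigr)\|\tilde z\|_{\bar q,b}+CL .
\]
The norm of $\tilde z$ is finite, so for small $\eps$ and large $\beta$ it can
be absorbed. This bounds $\|z\|_{q_0,b}$, and also $\|z\|_{q,b}$ if
$z(t_0)\leq L$. Testing \eqref{eq:lin} with translates of a fixed cutoff bounds
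$[z(t)]_b$. Finally, let $\psi(t)$ be a cutoff vanishing near $t_0$. Then
$\psi z$ solves \eqref{eq:lin} with zero data and the additional source
$\psi'z$. By \eqref{eq:heat}, the same argument lowers the reciprocal of the
exponent by up to $1/p$. Finitely many such steps reach $q$.
\end{proof}

\begin{lem}\label{lem:comp}
Let $(z_j,r_j,V_j,S_j)$ be bounded solutions of \eqref{eq:lin} as in
Lemma~\ref{lem:apriori}, with $|r_j|\leq\eps_j(z_j+1)$ and $\eps_j\to0$. Suppose
that $\|V_j\|_{p,0}$, $[z_j(t_0)]_b$ and, for each $q<\infty$, $\|S_j\|_{q,b}$
are bounded. Then along a subsequence $z_j(t_0)\to\mu$ vaguely,
$V_j\rightharpoonup V$ and $S_j\rightharpoonup S$ in $L^p_\loc$, and $z_j\to z$
in $L^q_\loc((t_0,t_1]\times\R^n)$ for all $q<\infty$. The limit is continuous
for $t>t_0$, and
\begin{equation}\label{eq:mild}
z=P_{t-t_0}\mu+\G(Vz+S).
\end{equation}
Moreover $z_j(t)\to z(t)$ vaguely, locally uniformly in $t\in(t_0,t_1]$. If
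$b>0$, $0<\theta<1$ and $t>t_0$, then
\begin{equation}\label{eq:usc}
\limsup_j\,[z_j(t,\theta\,\cdot)]_b\leq[z(t,\theta\,\cdot)]_b .
\end{equation}
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:apriori} and \eqref{eq:duh} with $\beta=0$. The term
$\Delta\G r_j$ tends to zero in $\|\cdot\|_{q_0,b}$. The other terms are
convolutions of the heat kernel with measures which are locally bounded and grow
at most exponentially, so they are precompact in $L^1_\loc(\bar I\times\R^n)$.
Interpolation gives the stated strong convergence, and also convergence in
$L^{p'}_\loc(\bar I\times\R^n)$ because $p'<q_0$. Hence
$V_jz_j\rightharpoonup Vz$, and \eqref{eq:mild} follows. For $t>t_0$ the source
$Vz+S$ lies in $L^q_\loc$ for some $q>(n+2)/2$, so $z$ is continuous. By
\eqref{eq:lin}, the functions $t\mapsto\int z_j\zeta\dd x$ are equicontinuous
for each $\zeta\in C_c^\infty$. Finally, a ball $B_1(x)$ contributes at most
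$C_\theta e^{-b(1-\theta)|x|}$ to the left side of \eqref{eq:usc}, and for
bounded $x$ vague convergence applies.
\end{proof}

Suppose that $t_1<0$, that $S=0$, and that $z$ is a possibly signed solution of
\eqref{eq:mild} with $\sup_t[z(t)]_b<\infty$. Iterating \eqref{eq:mild} gives
\begin{equation}\label{eq:picard}
\begin{aligned}
z(t)&=(t_0/t)^mP_{t-t_0}\mu&&\text{if }V=m/|t|,\\
|z(t)|&\leq(t_0/t)P_{t-t_0}|\mu|&&\text{if }0\leq V\leq1/|t| .
\end{aligned}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:wp}]
Suppose first that a regular solution satisfies $\|M_2\|_{p,0}\leq L$ on a
bounded interval $(0,T')$. By \eqref{eq:Mm}--\eqref{eq:r0},
Lemma~\ref{lem:apriori} and induction on $m$, all the norms $\|M_m\|_{q,0}$ with
$q<\infty$ are bounded. The gain term in \eqref{eq:CD} is at most
$C_mk^{-m}M_1M_{m+1}$, and the $d_k$ lie in a compact subset of $(0,\infty)$.
Duhamel's formula for $c_k$ then bounds $\sup_kk^m\|c_k\|_\infty$ on $[0,T')$ in
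terms of $m$, $L$, $T'$ and the data. This argument uses only (H1) and
$0\leq\kappa_{ij}\leq\kappa^*$.

Now replace $K(i,j)$ by $K(i,j)\mathbf 1_{i+j\leq N}$. The system becomes a
finite one together with uncoupled heat equations. It has a global regular
solution, since each $c_k$ is bounded a priori. Let $X(T')$ be the norm
$\|M_2\|_{p,0}$ on $(0,T')$, where $T'\leq1$. By \eqref{eq:duh}, \eqref{eq:Y},
\eqref{eq:r0} and \eqref{eq:heat},
\[
X(T')\leq C(T')^{1/p}+CX(T')^2
\]
uniformly in $N$. By continuity $X(T')\leq1$ for some $T'>0$ which depends on
the data only through the bounds (H3). The previous paragraph and parabolic
regularity allow us to let $N\to\infty$, and we obtain a regular solution.

For uniqueness, let $c,\bar c$ be two solutions and $e_k=|c_k-\bar c_k|$. Kato's
inequality gives
\[
\partial_t\sum k^2e_k-\Delta\sum d_kk^2e_k
\leq\sum_{i,j}K(i,j)(ij+j^2)\,e_i(c_j+\bar c_j)\leq C\sum k^2e_k .
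\]
Integrate against $\exp(-\sqrt{1+|x|^2})$ and apply Gronwall's lemma.
\end{proof}

Restarting the solution close to $T$, we also obtain the continuation criterion
\begin{equation}\label{eq:crit}
T<\infty\quad\Longrightarrow\quad\|M_2\|_{p,0}=\infty\ \text{ on }(0,T).
\end{equation}

\section{Proof for the second moment}\label{sec:M2}

We use the following Liouville theorem. It combines \cite[Theorems~1 and~4]{Q}
with \cite[Corollary~1.6]{MZ}.

\begin{theo}[\cite{MZ,Q}]\label{th:liou}
Let $n\leq5$ and $t_*\leq\infty$. A nonnegative classical solution of
$v_t=\Delta v+v^2$ on $(-\infty,t_*)\times\R^n$ is either zero or equal to
$1/(\sigma-t)$ for some finite $\sigma\geq t_*$.
\end{theo}

In the next three statements we assume $n\leq5$ and $T<\infty$.

\begin{prop}\label{prop:M2}
Let $\lambda_j\to0$, $a_j\in\R^n$ and
$u_j(t,x)=\lambda_j^2M_2(T+\lambda_j^2t,a_j+\lambda_jx)$. On each compact
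interval in $(-\infty,0)$, the quantities $\sup_t[u_j(t)]_0$ and
$\|u_j\|_{q,0}$, $q<\infty$, are bounded for large $j$. A subsequence converges,
in the sense of Lemma~\ref{lem:comp}, to $1/(\sigma-t)$ for some
$\sigma\in[0,\infty]$.
\end{prop}

\begin{proof}
We first make an observation. Let $v_j$ be parabolic rescalings of $M_2$, as in
the statement, with scales $\ell_j\to0$ and arbitrary centres in space and time.
Suppose that $\|v_j\|_{p,0}$ is bounded on compact subintervals of
$(-\infty,t_*)$. By \eqref{eq:Y} and \eqref{eq:err} with $A=\ell_j^{-2}$, $v_j$
solves \eqref{eq:lin} with $S_j=0$ and
\[
|r_j|+|V_j-v_j|\leq2\omega(\ell_j^{-2})(v_j+1).
\]
Testing with a space-time cutoff bounds $[v_j(t)]_0$. By Lemma~\ref{lem:comp}
and a diagonal argument, a subsequence converges in every $L^q_\loc$ to a
solution of $v_t=\Delta v+v^2$. This solution is classical, so
Theorem~\ref{th:liou} applies to it.

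It remains to prove the bound on $\|u_j\|_{p,0}$. For $0<t<T$ and
$0<\varrho\leq\sqrt t$, put
\[
E(t,\varrho)=\varrho\sup_x\|M_2\|_{L^p((t-\varrho^2,t)\times B_\varrho(x))},
\qquad\ell(t)=\sup\{\varrho\leq\sqrt t:E(t,\varrho)\leq1\}.
\]
The quantity $E$ is scale invariant and nondecreasing in $\varrho$, and $\ell$
is bounded below on compact subsets of $(0,T)$. It suffices to show that
$\ell(t)^2\geq c\,(T-t)$ on $[T/2,T)$ for some $c>0$.

If not, there are $t_j\in[T/2,T)$ with $T-t_j\geq2j\ell(t_j)^2$. Start at
$t=t_j$. Whenever some $t'$ with $|t'-t|\leq j\ell(t)^2$ has
$\ell(t')<\ell(t)/2$, move to $t'$. All the times examined lie within
$\frac43j\ell(t_j)^2\leq\frac23(T-t_j)$ of $t_j$, hence in a compact subset of
$[T/6,T)$. The process therefore stops at a time $t_j'$ such that, with
$\ell_j=\ell(t_j')$,
\[
\ell(t)\geq\ell_j/2\qquad\text{for }|t-t_j'|\leq j\ell_j^2 .
\]
Clearly $\ell_j\to0$, so $E(t_j',2\ell_j)>1$ for large $j$. Hence for suitable
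$x_j$ the functions $v_j=\ell_j^2M_2(t_j'+\ell_j^2t,x_j+\ell_jx)$ have norm
greater than $1/2$ in $L^p((-4,0)\times B_2)$. They are also bounded in
$\|\cdot\|_{p,0}$ on every bounded interval. The observation with $t_*=\infty$
shows that they converge to zero in $L^p_\loc$, a contradiction.
\end{proof}

\begin{lem}\label{lem:dich}
For $0<\delta<1/2$ there are $\theta,\lambda_0>0$ such that, for all $a$ and all
$\lambda\leq\lambda_0$,
\[
w(a,\lambda)\leq1-\delta\quad\Longrightarrow\quad
w(a,\lambda')\leq\delta\ \text{ for all }\lambda'\leq\theta\lambda .
\]
Consequently, at a gel point, $\lambda^2M_2^\lambda\to1/|t|$ as $\lambda\to0$,
in the sense of Lemma~\ref{lem:comp}.
\end{lem}

\begin{proof}
Along a convergent sequence in Proposition~\ref{prop:M2} we have
$w(a_j,\vartheta\lambda_j)\to\vartheta^2/(\sigma+\vartheta^2)$, locally
uniformly in $\vartheta>0$. If $w(a_j,\lambda_j)\leq1-\delta$, then
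$\sigma\geq\delta$, and the limit is at most $\delta/4$ for
$\vartheta\leq\theta:=\delta/2$. By compactness, the implication holds for small
$\lambda$ and $\lambda'\in[\theta^2\lambda,\theta\lambda]$. Since
$\delta<1-\delta$, it can be iterated. At a gel point it follows that
$\liminf_{\lambda\to0}w(a,\lambda)\geq1-\delta$ for all small $\delta$, so every
limit has $\sigma=0$.
\end{proof}

The next lemma is a version for \eqref{eq:CD} of the nondegeneracy of blow-up
proved by Giga and Kohn \cite{GK} for the semilinear heat equation. For
$\eta\geq0$ set
\[
H(a,\lambda)=[Y_\eta(T-\lambda^2,a+\lambda\,\cdot)]_1+\lambda^{-1/(2p)} .
\]

\begin{lem}\label{lem:eps}
There are $\delta_0,\theta_0\in(0,1)$ and $C$, independent of $\eta$ and $a$,
such that if $\lambda\leq\delta_0$ and $\lambda^2H(a,\lambda)\leq\delta_0$, then
\[
\|Y_\eta\|_{L^p((T-\theta_0^2\lambda^2,T)\times B_\lambda(a))}
\leq C\lambda H(a,\lambda).
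\]
\end{lem}

\begin{proof}
By \eqref{eq:ptw}, $[(P_{1-\theta^2}\mu)(\theta\,\cdot)]_1\leq C_0[\mu]_1$ for
all $\theta\leq1/2$. Fix $\theta=\theta_0\leq1/2$ with
$C_0+\theta^{-1/(2p)}<\theta^{-1/p}$. We claim that
\begin{equation}\label{eq:step}
H(a,\theta\lambda)\leq\theta^{-1/p}H(a,\lambda)
\end{equation}
whenever $\lambda$ and $\lambda^2H(a,\lambda)$ are small enough. Otherwise take
a sequence of counterexamples $(\eta_j,a_j,\lambda_j)$ with
$\lambda_j^2H_j\to0$, where $H_j=H(a_j,\lambda_j)$. Apply Lemma~\ref{lem:comp}
with $b=1$ to $z_j=Y_{\eta_j}^{\lambda_j}/H_j$ on $(-1,-\theta^2)$. The
hypothesis on $r_j$ follows from \eqref{eq:err} with $A=H_j\to\infty$. By
\eqref{eq:Y} and Proposition~\ref{prop:M2}, $\|V_j\|_{p,0}$ is bounded.
Moreover $V_j\leq\kappa^*\lambda_j^2H_jz_j\to0$ in $L^1_\loc$. The limit is thus
$P_{t+1}\mu$ with $[\mu]_1\leq1$, and \eqref{eq:usc} contradicts the choice of
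$\theta$.

Since $\theta^{2-1/p}<1$, the estimate \eqref{eq:step} can be iterated. Also
$H(a',\lambda)\leq CH(a,\lambda)$ for $a'\in B_\lambda(a)$. For small $\delta_0$
we therefore have $H(a',\lambda_i)\leq C\theta^{-i/p}H(a,\lambda)$ for all such
$a'$, where $\lambda_i=\theta^i\lambda$. Lemma~\ref{lem:apriori} at scale
$\lambda_i$ gives
\[
\int_{T-\theta^2\lambda_i^2}^{T-\theta^4\lambda_i^2}
\int_{B_{\lambda_i}(a')}Y_\eta^p\leq C\lambda_i^{n+2}\theta^{-i}H(a,\lambda)^p .
\]
Cover $B_\lambda(a)$ by $C\theta^{-in}$ such balls and sum over $i\geq0$.
\end{proof}

We shall use twice a property of the cutoff $\chi$. With $\varpi=1-|x|^2$,
\[
d\,\Delta\varpi^4+\vartheta\,x\cdot\nabla\varpi^4
=48d|x|^2\varpi^2-8(nd+\vartheta|x|^2)\varpi^3 .
\]
For $d\in[\inf d_k,\sup d_k]$ and $0\leq\vartheta\leq1$ this is positive when
$\varpi>0$ is small. Hence, for all such $d$ and $\vartheta$,
\begin{equation}\label{eq:chi}
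d\,\Delta\chi+\vartheta\,x\cdot\nabla\chi\geq-C_1\chi\qquad\text{on }\R^n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:gel}]
For (i) and (iii) we use a test function argument of the kind found in
\cite{EMP}. Choose $L$ with $\kappa_{ij}\geq1/2$ for $i,j>L$. For $\eta>0$ put
\[
k'=(k-L)_+,\qquad h(y)=e^{-y}-1+y,\qquad g(k)=\eta^{-2}h(\eta k'),\qquad
Y=\sum g(k)c_k .
\]
Since $(i+j)'\geq i'+j'$ and $h$ is increasing,
\[
g(i+j)-g(i)-g(j)\geq\eta^{-2}(1-e^{-\eta i'})(1-e^{-\eta j'}).
\]
Moreover $k(1-e^{-\eta k'})/\eta\geq g(k)$, because $h(y)\leq y(1-e^{-y})$. So
\eqref{eq:weak} gives
\begin{equation}\label{eq:kaplan}
\partial_tY\geq\Delta\sum d_kg(k)c_k+\tfrac14Y^2 .
\end{equation}

(i) By uniqueness the solution is periodic. If $c_k(0)\not\equiv0$, then
$c_k,c_{2k},c_{4k},\dots$ are positive for $t>0$. The mean $y$ of $Y$ over a
period cell is then positive and satisfies $y'\geq y^2/4$. Thus $T<\infty$.

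(iii) Suppose that such an extension exists. Since $M_1\in L^2(U)$, the identity
\eqref{eq:weak} holds in $U$ for bounded weights, with a reaction term in
$L^1(U)$. By \eqref{eq:mass} it also holds for our $g$, as $g(k)-k/\eta$ is
bounded. Let $R^2=40C_1\lambda^2$, and take $\lambda$ so small that
$[T-\lambda^2,T+40\lambda^2]\times\bar B_R(a)\subset U$. The function
$y(t)=\int Y(t,a+Rx)\chi(x)\dd x$ is absolutely continuous on this time
interval. By \eqref{eq:kaplan}, \eqref{eq:chi} and Jensen's inequality,
\[
y'\geq\frac{y^2}4-\frac y{40\lambda^2}.
\]
At time $T-\lambda^2$, $Y$ tends to $\frac12\sum(k')^2c_k\geq\frac14M_2-C$ as
$\eta\to0$. By Lemma~\ref{lem:dich} we can choose first $\lambda$ and then
$\eta$ so that $y(T-\lambda^2)\geq1/(5\lambda^2)$. Then $y'\geq y^2/8$
afterwards, and $y$ becomes infinite by time $T+39\lambda^2$. This is a
contradiction.

(ii) If $\sup_aw(a,\lambda)\to0$, then for $\eta=0$ we have
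$\sup_a\lambda^2H(a,\lambda)\to0$, and Lemma~\ref{lem:eps} contradicts
\eqref{eq:crit}. So there are $\delta\in(0,1/2)$, $a_j$ and $\lambda_j\to0$ with
$w(a_j,\lambda_j)>\delta$. By Lemma~\ref{lem:dich},
\[
w(a_j,\lambda)>1-\delta\qquad\text{for }\lambda_j/\theta\leq\lambda\leq\lambda_0 .
\]
In the periodic case we may take $(a_j)$ bounded. If $M_1(0)\in L^1$, test
\eqref{eq:mass} with $\exp(-\eps\sqrt{1+|x|^2})$ and let $\eps\to0$. This gives
$M_1(t)\in L^1$, so $M_2(t)\leq(M_1M_3)^{1/2}$ belongs to $L^2$. Hence
$w(a,\lambda_0)\to0$ as $|a|\to\infty$, and $(a_j)$ is again bounded. Any limit
point $a$ has $w(a,\lambda)\geq1-\delta$ for all $\lambda\leq\lambda_0$, and is
a gel point.
\end{proof}

\section{Proof for the size distribution}\label{sec:size}

In this section $n\leq5$ and $a$ is a fixed gel point. Put
\[
Z(\lambda)=\int M_3^\lambda(-1,x)\chi(x)\dd x=\frac{s(\lambda)}{\lambda^2},
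\qquad N(\lambda)=\lambda^2Z(\lambda)^2 .
\]
Both tend to infinity as $\lambda\to0$, since $Z\geq w/\lambda^2$. By
\eqref{eq:Mm}, \eqref{eq:err}, Proposition~\ref{prop:M2} and
Lemma~\ref{lem:dich}, the potential in the equation for $M_m^\lambda$, $m=3,4$,
is bounded in $\|\cdot\|_{p,0}$ on compact subintervals of $(-\infty,0)$ and
converges to $m/|t|$. After dividing $M_m^\lambda$ by any factor which tends to
infinity, the hypothesis on $r_j$ in Lemma~\ref{lem:comp} holds by
\eqref{eq:err}.

\begin{lem}\label{lem:M3}
As $\lambda\to0$, $M_3^\lambda/Z(\lambda)\to|t|^{-3}$ in the sense of
Lemma~\ref{lem:comp}. For each $q<\infty$ these functions are eventually bounded
in $\|\cdot\|_{q,1}$ on compact subintervals of $(-\infty,0)$. In particular
$Z(\theta\lambda)/Z(\lambda)\to\theta^{-6}$ for every $\theta>0$.
\end{lem}

\begin{proof}
Test the equation for $M_3$ with $(T-t)^{-n/2}\chi((x-a)/\sqrt{T-t})$. The
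reaction term is nonnegative, so \eqref{eq:chi} gives
$\frac{\mathrm d}{\mathrm dt}Z\geq-C_1Z/(T-t)$, where $Z$ is evaluated at
$\sqrt{T-t}$. Thus, for some $c_0>0$,
\begin{equation}\label{eq:Zlow}
Z(\lambda/2)\geq c_0Z(\lambda).
\end{equation}
Let $A(\lambda)=[M_3^\lambda(-1)]_1$, so that $Z\leq CA$. We claim that for some
$C$ and all small $\lambda$,
\begin{equation}\label{eq:AZ}
A(\lambda/2)\leq\tfrac12c_0A(\lambda)+CZ(\lambda/2).
\end{equation}
Otherwise there are $\lambda_j\to0$ with
$A(\lambda_j/2)>\frac12c_0A(\lambda_j)+jZ(\lambda_j/2)$. By Lemma~\ref{lem:comp}
and \eqref{eq:picard}, a subsequence of $M_3^{\lambda_j}/A(\lambda_j)$ converges
on $(-1,-1/4]$ to $|t|^{-3}P_{t+1}\mu$ with $\mu\geq0$. The ratio
$A(\lambda_j/2)/A(\lambda_j)$ is bounded by \eqref{eq:usc}, so
$Z(\lambda_j/2)/A(\lambda_j)\to0$. Positivity of the heat kernel forces $\mu=0$.
Then \eqref{eq:usc} gives $A(\lambda_j/2)/A(\lambda_j)\to0$, a contradiction.

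By \eqref{eq:Zlow} and \eqref{eq:AZ}, the ratio $\varrho=A/Z$ satisfies
$\varrho(\lambda/2)\leq\frac12\varrho(\lambda)+C$. It is bounded on compact sets
of small positive $\lambda$. Therefore
\begin{equation}\label{eq:doub}
A(\lambda)\leq CZ(\lambda)\qquad\text{for all small }\lambda .
\end{equation}

Now let $\lambda_j\to0$ and $z_j=M_3^{\lambda_j}/Z(\lambda_j)$. For $R=2^i$,
\eqref{eq:doub} and \eqref{eq:Zlow} bound $[z_j(-R^2,R\,\cdot)]_1$, and hence
$[z_j(-R^2)]_1$. Lemmas~\ref{lem:apriori} and~\ref{lem:comp} give the stated
bounds and a subsequential limit $|t|^{-3}h$ on $(-\infty,0)\times\R^n$. Here
$h\geq0$ and $\int h(-1)\chi=1$. By \eqref{eq:picard} and \eqref{eq:doub}, the
functions $h_R(t,x)=h(R^2t,Rx)$ satisfy
\[
h_R(t)=P_{t+1}h_R(-1)\quad(-1<t<0),\qquad[h_R(-1)]_1\leq C\int h_R(-1)\chi ,
\]
with $C$ independent of $R$. For $R\geq2$, a lower bound on the heat kernel
gives
\[
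1=\int h_R(-R^{-2},x/R)\chi(x)\dd x\geq c\int h_R(-1)\chi .
\]
So $[h_R(-1)]_1\leq C$. By \eqref{eq:ptw}, $|\nabla h|\leq C/R$ on
$[-R^2/2,0)\times B_R$. Letting $R\to\infty$, we find that $h$ is constant, and
thus $h\equiv1$.
\end{proof}

\begin{lem}\label{lem:M4}
The quantity $B(\lambda)=[M_4^\lambda(-1)]_2$ satisfies
$B(\lambda)\leq CN(\lambda)$ for small $\lambda$.
\end{lem}

\begin{proof}
By \eqref{eq:ptw} there is $C_0$ with
$[(P_{1-\theta^2}\mu)(\theta\,\cdot)]_2\leq(C_0-1)[\mu]_2$ for all
$\theta\leq1/2$. We claim that for each such $\theta$ there is $C_\theta$ with
\begin{equation}\label{eq:B}
B(\theta\lambda)\leq C_0\theta^{-8}B(\lambda)+C_\theta N(\lambda)
\qquad\text{for small }\lambda .
\end{equation}
Otherwise take $\lambda_j\to0$ violating \eqref{eq:B} with $C_\theta=j$. Write
$B_j=B(\lambda_j)$, $N_j=N(\lambda_j)$ and $z_j=M_4^{\lambda_j}/(B_j+N_j)$. By
\eqref{eq:Mm} the source in the equation for $z_j$ satisfies
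\[
0\leq S_j\leq\frac{CN_j}{B_j+N_j}
\Bigl(\frac{M_3^{\lambda_j}}{Z(\lambda_j)}\Bigr)^2 .
\]
By Lemma~\ref{lem:M3} it is bounded in every norm $\|\cdot\|_{q,2}$ on
$(-1,-\theta^2)$. So Lemma~\ref{lem:comp} applies with $b=2$, and
$B(\theta\lambda_j)/(B_j+N_j)$ is bounded. This forces $N_j/B_j\to0$, and then
$S_j\to0$. The limit of $z_j$ is $|t|^{-4}P_{t+1}\mu$ with $[\mu]_2\leq1$. By
\eqref{eq:usc}, $\limsup B(\theta\lambda_j)/B_j\leq(C_0-1)\theta^{-8}$, a
contradiction.

By Lemma~\ref{lem:M3}, $N(\theta\lambda)/N(\lambda)\to\theta^{-10}$. Choose
$\theta$ with $C_0\theta^2\leq1/4$. Then for small $\lambda$ the ratio
$\varrho=B/N$ satisfies $\varrho(\theta\lambda)\leq\frac12\varrho(\lambda)+C$,
so it is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Part (i) follows from Lemmas~\ref{lem:dich} and~\ref{lem:M3}, since
$s=\lambda^2Z$.

\smallskip\noindent\emph{Step 1: the Laplace transform.}
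Define measures on $[0,\infty)$ and their transforms by
\[
\nu^\lambda(t,x)=\lambda^2\sum_kk^2c_k^\lambda(t,x)\,\delta_{k/s},\qquad
\phi^\lambda(t,x,\eta)=\int\frac{1-e^{-\eta\xi}}\xi\,\nu^\lambda(\mathrm d\xi)
=\eta\lambda^2Y^\lambda_{\eta/s}.
\]
The moments of $\nu^\lambda$ of orders $0,1,2$ are
\[
\nu_0^\lambda=\lambda^2M_2^\lambda,\qquad
\nu_1^\lambda=M_3^\lambda/Z(\lambda),\qquad
\nu_2^\lambda=M_4^\lambda/N(\lambda).
\]
We know that $\nu_0^\lambda\to|t|^{-1}$ and $\nu_1^\lambda\to|t|^{-3}$. By
\eqref{eq:Y} and \eqref{eq:err} with $A=\lambda^{-2}$,
\begin{equation}\label{eq:phi}
\begin{gathered}
\partial_t\phi^\lambda=\Delta(\phi^\lambda+r)
+\phi^\lambda\partial_\eta\phi^\lambda+e,\\
|r|\leq\omega(\lambda^{-2})(\phi^\lambda+\eta),\qquad
|e|\leq\eta\,\omega(\lambda^{-2})(\nu_0^\lambda+1)\nu_0^\lambda .
\end{gathered}
\end{equation}
Also $0\leq\partial_\eta\phi^\lambda\leq\nu_0^\lambda$ and
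$0\leq\phi^\lambda\leq\eta\nu_0^\lambda$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
\bigl|\phi^\lambda-\eta\nu_0^\lambda+\tfrac12\eta^2\nu_1^\lambda\bigr|
\leq\tfrac16\eta^3\nu_2^\lambda .
\end{equation}
The measure $\nu_*(t)=\xi^2G(t,\xi)\dd\xi$ has Laplace transform
$(t^2+2\eta)^{-1/2}$. Its mass is $|t|^{-1}$, its first moment is $|t|^{-3}$,
and the transform corresponding to $\phi^\lambda$ is
\[
\phi_*(t,\eta)=\sqrt{t^2+2\eta}-|t| .
\]
This function equals $\alpha$ along the curve
$\eta_\alpha(t)=\alpha|t|+\alpha^2/2$.

\smallskip\noindent\emph{Step 2: contraction along characteristics.}
Fix $\alpha>0$. We show that
\begin{equation}\label{eq:char}
z^\lambda(t,x):=\phi^\lambda(t,x,\eta_\alpha(t))\longrightarrow\alpha
\end{equation}
in the sense of Lemma~\ref{lem:comp}. By \eqref{eq:phi},
\[
\partial_tz^\lambda=\Delta(z^\lambda+r)+W^\lambda(z^\lambda-\alpha)+e,
\qquad0\leq W^\lambda\leq\nu_0^\lambda ,
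\]
where $W^\lambda=\partial_\eta\phi^\lambda(t,x,\eta_\alpha(t))$.
Lemma~\ref{lem:comp} applies with $b=0$ on every compact subinterval of
$(-\infty,0)$. Let $z$ be a subsequential limit and $D=z-\alpha$. For every
$t_0<0$, $D$ satisfies \eqref{eq:mild} with $S=0$ and a potential between $0$
and $1/|t|$. By \eqref{eq:picard} and \eqref{eq:ptw}, for fixed $(t,x)$ and
large $R$,
\begin{equation}\label{eq:contr}
|D(t,x)|\leq\frac{R^2}{|t|}\,P_{t+R^2}|D(-R^2)|(x)
\leq\frac{CR^2}{|t|}\,[D(-R^2,R\,\cdot)]_2 .
\end{equation}
To estimate the right side, use \eqref{eq:taylor} at time $-R^2$ with
$\eta=\eta_\alpha(-R^2)=\alpha R^2+\alpha^2/2$. For this value,
\[
\frac\eta{R^2}-\frac{\eta^2}{2R^6}
=\alpha-\frac{\alpha^3}{2R^4}-\frac{\alpha^4}{8R^6}.
\]
By Lemmas~\ref{lem:M4} and~\ref{lem:M3},
\[
\limsup_{\lambda\to0}\,[\nu_2^\lambda(-R^2,R\,\cdot)]_2
=\limsup_{\lambda\to0}\frac{B(R\lambda)}{N(\lambda)}\leq CR^{-10},
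\]
with $C$ independent of $R$. Passing to vague limits in \eqref{eq:taylor}, we
obtain
\[
[D(-R^2,R\,\cdot)]_2\leq C_\alpha(R^{-4}+R^6R^{-10}),\qquad R\geq1 .
\]
So \eqref{eq:contr} gives $|D(t,x)|\leq C_\alpha R^{-2}/|t|$. Letting
$R\to\infty$ proves \eqref{eq:char}.

\smallskip\noindent\emph{Step 3: proof of \textup{(ii)}.}
Fix $t<0$. Let $\nu_j$ be nonnegative measures whose masses and first moments
converge to those of $\nu_*(t)$, and whose transforms converge to
$\phi_*(t,\eta)$ for a dense set of $\eta>0$. The $\nu_j$ are tight, and any
weak limit has transform $\phi_*(t,\cdot)$. Differentiating in $\eta$ shows that
this limit is $\nu_*(t)$. Since the first moments converge,
$\int f\dd\nu_j\to\int f\dd\nu_*(t)$ for every continuous $f$ of linear growth.

Apply this to $\int\nu^\lambda(t,x)\zeta(x)\dd x$, where $0\leq\zeta\in C_c$ and
$\int\zeta=1$. By \eqref{eq:char}, we obtain the vague convergence in
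\eqref{eq:conv}. Next, every sequence $\lambda\to0$ has a subsequence along
which $\nu_0^\lambda$, $\nu_1^\lambda$ and the $z^\lambda$ with rational
$\alpha$ converge almost everywhere. Along it, \eqref{eq:conv} holds almost
everywhere. The left side of \eqref{eq:conv} is bounded by
$C(\nu_0^\lambda+\nu_1^\lambda)$, which is eventually bounded in every
$L^q_\loc$. This gives the strong convergence.

\smallskip\noindent\emph{Step 4: proof of \textup{(iii)}.}
Fix $\eta>0$, $x_0\in\R^n$ and $\vartheta\in(0,1)$. Consider the quantity $H$ of
Lemma~\ref{lem:eps} for $Y_{\eta/s}$, at the point $a+\lambda x_0$ and the scale
$\vartheta\lambda$. We have
\[
(\vartheta\lambda)^2H=\frac{\vartheta^2}\eta\,
[\phi^\lambda(-\vartheta^2,x_0+\vartheta\,\cdot\,,\eta)]_1+o(1).
\]
The functions $\phi^\lambda(-\vartheta^2,\cdot,\eta)$ are bounded in
$[\,\cdot\,]_0$ and converge vaguely to
$\phi_*(-\vartheta^2,\eta)\leq\sqrt{2\eta}$. So the upper limit of this
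expression is at most $C\vartheta^2\eta^{-1/2}$. For small $\vartheta$,
Lemma~\ref{lem:eps} therefore bounds $\phi^\lambda(\cdot,\cdot,\eta)$ in
$L^p((-\theta_0^2\vartheta^2,0)\times B_\vartheta(x_0))$. Together with
$\phi^\lambda\leq\eta\nu_0^\lambda$, this bounds it in $L^p((-1,0)\times B_R)$
for every $R$.

Let $0\leq\zeta\in C_c^\infty$ with $\int\zeta=1$, and put
$\Phi^\lambda(t,\eta)=\int\phi^\lambda(t,x,\eta)\zeta(x)\dd x$. By \eqref{eq:Y},
$\partial_t\Phi^\lambda(\cdot,\eta)$ is bounded in $L^{p/2}(-1,0)$, and $p/2>1$.
Thus $\Phi^\lambda(t,\eta)\to\phi_*(t,\eta)$ uniformly for $t\in[-1,0)$. Now
\[
\frac{\Phi^\lambda(t,\eta)}\eta=\int_0^\infty e^{-\eta\xi}F^\lambda(t,\xi)\dd\xi,
\qquad
F^\lambda(t,\xi)=\lambda^2s\int\sum_{k>\xi s}kc_k^\lambda(t,x)\,\zeta(x)\dd x .
\]
The same relation links $\phi_*$ and
$F_*(t,\xi)=\int_\xi^\infty\xi'G(t,\xi')\dd\xi'$ for $t\leq0$. Let
$\lambda_j\to0$ and $t_j\to t$, with $t_j\in[-1,0)$. By the continuity theorem
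for Laplace transforms \cite[XIII.1]{Fe}, the primitives of
$F^{\lambda_j}(t_j,\cdot)$ converge to that of $F_*(t,\cdot)$. These functions
are monotone in $\xi$ and $F_*$ is continuous, so
$F^{\lambda_j}(t_j,\xi_0)\to F_*(t,\xi_0)$. This proves (iii) for smooth
nonnegative $\zeta$, and the general case follows by approximation.
\end{proof}

\section{Proofs for equal diffusion rates}\label{sec:equal}

Here $d_k\equiv1$ and $K(i,j)=ij$, so that
\[
\partial_tM_2=\Delta M_2+M_2^2,\qquad\partial_tM_3=\Delta M_3+3M_2M_3 .
\]
Let $\tau=-\log(T-t)$ and $y=(x-a)/\sqrt{T-t}$. The functions $W=(T-t)M_2$ and
$z=(T-t)^3M_3$ satisfy
\begin{equation}\label{eq:sim}
W_\tau=\mathcal LW-W+W^2,\qquad z_\tau=\mathcal Lz+3(W-1)z,\qquad
\mathcal L=\Delta-\tfrac12y\cdot\nabla .
\end{equation}
The operator $\mathcal L$ is self-adjoint in $L^2(\rho)$, where
$\rho=(4\pi)^{-n/2}e^{-|y|^2/4}$. It has compact resolvent and spectral gap
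$1/2$. We write $\|\cdot\|$ for the norm of $L^2(\rho)$, and a bar for the mean
with respect to $\rho$.

\begin{proof}[Proof of Theorem~\ref{th:equal}]
All the terms $r$ and $e$ now vanish. Interior parabolic estimates turn the
$L^q$ bounds of Sections~\ref{sec:M2} and~\ref{sec:size} into H\"older bounds.
Hence $\nu_0^\lambda$, $\nu_1^\lambda$ and $z^\lambda$ converge locally
uniformly. Step~3 above, applied along convergent sequences of points $(t,x)$,
gives the locally uniform convergence in \eqref{eq:conv}. The same estimates
show that $W$ is bounded, and that $M_3^\lambda(-1,y)\leq CZ(\lambda)e^{|y|}$.
By dominated convergence, with $\lambda=e^{-\tau/2}$,
\begin{equation}\label{eq:zbar}
\bar z(\tau)/(\lambda^4s(\lambda))\to1,\qquad z/\bar z\leq Ce^{|y|}.
\end{equation}
It remains to show that $\log\bar z$ converges.

Put $v=W-1$. We use the following consequence of the classification of blow-up
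in \cite{Ve} (see also \cite{FL}): if a nonnegative solution of
$u_t=\Delta u+u^2$ has $W$ bounded and $W\to1$ locally uniformly, then
$\|v\|=O(1/\tau)$. By \eqref{eq:sim}, $\bar v'=\bar v+\|v\|^2$. Since $\bar v$
is bounded,
\[
\bar v(\tau)=-\int_\tau^\infty e^{\tau-\tau'}\|v(\tau')\|^2\dd\tau'=O(\tau^{-2}).
\]
Let $g=z/\bar z-1$ and $\beta=\bar z'/\bar z=3\int v(1+g)\rho$. Then $\bar g=0$
and $g_\tau=\mathcal Lg+(3v-\beta)(1+g)$. By \eqref{eq:zbar}, H\"older's
inequality and the boundedness of $v$,
\[
\|v(1+g)\|\leq C\|v\|_{L^3(\rho)}=O(\tau^{-2/3}).
\]
In particular $\beta\to0$. The spectral gap gives, for large $\tau$,
\[
\frac12\frac{\mathrm d}{\mathrm d\tau}\|g\|^2
\leq-\frac14\|g\|^2+C\tau^{-2/3}\|g\| ,
\]
so $\|g\|=O(\tau^{-2/3})$. Therefore
$|\beta|\leq3|\bar v|+3\|v\|\|g\|=O(\tau^{-5/3})$, which is integrable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:high}]
We use an explicit self-similar solution due to Galaktionov and V\'azquez
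\cite{GV}. Let $\delta=\sqrt{1+n/2}-2$, which lies in $(0,1)$ for
$7\leq n\leq15$, and set
\[
a_0=4\delta(1-\delta),\qquad
W_*(y)=\frac{24a_0}{(a_0+|y|^2)^2}+\frac{24\delta}{a_0+|y|^2}.
\]
Expanding in powers of $(a_0+|y|^2)^{-1}$ shows that $\mathcal LW_*=W_*-W_*^2$.
Take $c_1(0)=W_*$ and $c_k(0)=0$ for $k\geq2$. By uniqueness of bounded
solutions of the equation for $M_2$,
\[
M_2(t,x)=(1-t)^{-1}W_*\bigl(x/\sqrt{1-t}\bigr)
\]
as long as $t<\min(T,1)$. By \eqref{eq:crit} it follows that $T=1$. Also
$w(0,\lambda)=\int W_*\chi>0$ for all $\lambda\leq1$.

With $a=0$, \eqref{eq:sim} becomes $z_\tau=\mathcal Az$, where
$\mathcal A=\mathcal L+3(W_*-1)$ and $z(0)=W_*$. The operator $\mathcal A$ is a
bounded perturbation of $\mathcal L$. Its largest eigenvalue $\gamma$ is simple
and has a positive eigenfunction. A computation gives
\[
\mathcal A(W_*^3)=6W_*|\nabla W_*|^2 ,
\]
so the Rayleigh quotient of $W_*^3$ is positive and $\gamma>0$. Hence
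$e^{-\gamma\tau}z(\tau)$ converges in $L^2(\rho)$ to a positive function. Since
$\lambda^4s(\lambda)=\int z(\tau)\chi$ and $e^{-\tau}=\lambda^2$, the theorem
follows.
\end{proof}

\end{document}
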